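\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\Hyp}{\mathrm{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cone}{\operatorname{Cone}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{L$^2$-invisibility and uniformly contractible manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a complete, uniformly contractible Riemannian metric of bounded geometry on $\bbR^{13}$ which is $L^2$-invisible, i.e.~the Laplacian on square integrable forms is invertible in every degree. This disproves the zero-in-the-spectrum conjecture for uniformly contractible manifolds of bounded geometry in all dimensions from $13$ on.
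\end{abstract}
\maketitle

\section{Introduction}

The \emph{zero-in-the-spectrum conjecture} goes back to Gromov~\cite{gromov}. It predicts that a sufficiently large complete Riemannian manifold $M$ satisfies
\[0\in\operatorname{spec}(\Delta_p)\quad\text{for some }p\ge0,\]
where $\Delta_p$ is the Laplacian on $L^2$-forms of degree $p$. We call $M$ \emph{$L^2$-invisible} if this fails. Equivalently, the unreduced $L^2$-cohomology of $M$ is zero in all degrees~\cite[Section~2]{lott}.

The conjecture has two standard forms. In the first, $M$ is the universal covering of a closed aspherical manifold. The second forgets the group action and keeps two geometric properties of such a covering, see~\cite[Section~1]{lott} and~\cite{yu97}. One is \emph{bounded geometry}: the injectivity radius is bounded below, and the curvature tensor and each of its covariant derivatives are bounded. The other is \emph{uniform contractibility}: for every $r$ there is $r'$ such that each ball of radius $r$ contracts inside the concentric ball of radius $r'$. The second form is known for surfaces and for hyperEuclidean manifolds (see~\cite{lott}). By theorems of Yu it also holds if $M$ has finite asymptotic dimension~\cite{yu97} or embeds coarsely into Hilbert space~\cite{yu00}.

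Invisible objects exist once the hypotheses are weakened. Farber and Weinberger~\cite{fw} found closed manifolds with $L^2$-invisible universal covering, see also~\cite{hrs}. These coverings are not contractible. Sauer and Thumann~\cite{st} found invisible groups of type $F_\infty$. These groups have infinite cohomological dimension. We show that invisibility is compatible with being a uniformly contractible manifold.

\begin{theorem}\label{thm:main}
For every $d\ge13$ there is a complete, uniformly contractible Riemannian metric of bounded geometry on $\bbR^d$ such that $0\notin\operatorname{spec}(\Delta_p)$ for all $p$.
\end{theorem}

So the second form of the conjecture is false. Our metrics come without a cocompact group of isometries, and we do not decide the first form. The theorem shows that any proof of it has to use more than the two geometric properties above. We have not tried to optimize the dimension.

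The manifold is a pointed limit of $S^{12}\times[0,\infty)$ with a metric $dt^2+g_t$. If $g_t$ is simply rescaled at an exponential rate, the limit is hyperbolic space, where zero is in the spectrum in the two middle degrees only. To remove it there, we carry along a complex of forms on $S^{12}$ on which the wedge pairing is null-homotopic (Section~\ref{sec:data}). Such a complex can be pushed into a collar of a hypersurface, and stretching the collar makes its $L^2$-norm small. What is left over in the middle degree is a quadratic space. By enlarging the complex we can apply to this space any approximately local isometry from the identity component. Both operations can be done so that the local complexity returns to a fixed bound (Section~\ref{sec:operations}). In Section~\ref{sec:proof} we use a tower of expanders in $S^{12}$ to choose the isometries so that they expand a Lagrangian and contract a complement. This kills the $L^2$-cohomology. The expanders have large girth, and this gives uniform contractibility.

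\vspace{1mm}
{\it Related work}: Dranishnikov, Ferry and Weinberger~\cite{dfw} constructed uniformly contractible manifolds with unexpected large scale behaviour, but without bounded geometry. Expanders were used against Baum--Connes type conjectures in~\cite{hls}. The closest work is OpenAI's counterexample to the coarse Novikov conjecture~\cite{openai}, which is a union of finite graphs. Congruence fibres of growing depth, joined by twisted edges, appear there, and so does the transfer of operators to fibrewise constant vectors. We use both ideas in Subsections~\ref{ss:tower} and~\ref{ss:lagrangians}. Section~\ref{sec:data} is a concrete version of Ranicki's algebraic surgery~\cite{ranicki}, and Lemma~\ref{lem:routing} is a form of Higman's linearization trick. Alternating an amplifying step with a step that restores the local complexity is familiar from the zig-zag construction~\cite{rvw}.

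\section{Isotropic complexes of forms}\label{sec:data}

Throughout, $m=6$, $n=2m$, and $N$ is the oriented $n$-sphere. We use only that $m$ is even and that $m+2<n-2$. We will put infinitely many metrics on $N$, so all statements are about uniformity.

\subsection{Uniform bounds}
Consider a metric on $N$, possibly together with a second metric, a smooth triangulation, a collared hypersurface or an embedded graph. Its \emph{complexity} is the collection of its bounded geometry constants. These are a lower bound for the injectivity radius, bounds for all derivatives in normal coordinates, bi-Lipschitz constants for the second metric and the simplices, and a lower bound for the size of regular neighbourhoods. Complexity is local. In particular it gives no upper bound for the lengths of the edges of a graph. A \emph{bound} is such a collection of constants. In a statement, \emph{bounded} means bounded in terms of the bounds for the given objects.

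Triangulation (also relative to a subcomplex, after a bounded subdivision), general position, smoothing and the choice of regular neighbourhoods can be carried out with bounded complexity, since they consist of a bounded number of rounds of disjoint local modifications. See~\cite{cms}, \cite[Section~2]{attie} and~\cite[Appendix~A]{mw}. Also, a metric with bounds on curvature and injectivity radius can be mollified, at the cost of a bi-Lipschitz factor $2$, so that its whole complexity depends on these two bounds only.

A \emph{based space} is a finite-dimensional Euclidean space with an orthonormal basis whose members are placed at points of $N$. Its complexity is the largest number of basis vectors in a unit ball. Let $\Omega$ be the complex of forms $\omega$ with $\omega,d\omega\in L^2$, with the graph norm. A linear map between such spaces is \emph{controlled} if its norm and the distance by which it moves supports are bounded. A \emph{summand} is the image of a controlled idempotent. A map is \emph{rational} if it is a rational matrix, or if it sends basis vectors to forms which are polynomial with rational coefficients on the simplices of the triangulation. Its complexity then includes the denominators and the polynomial degrees.

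Let $C$ be the simplicial cochain complex of $N$. We use two standard facts, both proved by local formulas.
\begin{itemize}
\item The Whitney map $w\colon C\to\Omega$ is a controlled homotopy equivalence, cf.~\cite{gks}. If $I$ denotes integration over simplices, every rational cochain map $j$ into $\Omega$ is rationally homotopic to $wIj$~\cite[Chapter~2]{dupont}.
\item The wedge pairing of Whitney forms induces Poincar\'e--Lefschetz duality as a controlled rational homotopy equivalence, for $N$ and for its triangulated submanifolds of codimension zero.
\end{itemize}

A complex is \emph{split exact in degree $k$} if its identity is controlled homotopic to a map that vanishes in degree $k$. The cocycles of degree $k-1$ then form a summand. The property is invariant under controlled homotopy equivalence. It passes from the outer terms of a degreewise split short exact sequence to the middle term: lift both homotopies and compose the two resulting maps.

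A bounded family of operators is \emph{approximable} if for every $\eta>0$ its members are within $\eta$ of operators controlled by a common bound. This property is preserved by sums, products, adjoints and continuous functional calculus.

\subsection{Quadratic spaces}
A \emph{quadratic space} is a real vector space $P$ with a nondegenerate symmetric form $\langle\,,\rangle$ and a surjection $J\colon B\to P$ from a based space of \emph{generators}. We require that the Gram matrix $\Phi=J^*J$ is controlled and that $\Phi\Phi'\Phi=\Phi$ for some controlled $\Phi'$. The idempotent $\Phi'\Phi$ makes $P$ a summand of $B$. The words \emph{isometry} and \emph{skew} and the symbol $\perp$ refer to the form.

For a summand $Q$ let $\Hyp(Q)=Q^*\oplus Q$ with the form $\langle(y,\mu),(y',\mu')\rangle=-\mu(y')-\mu'(y)$. If $F\subset P$ is an isotropic summand, the usual formulas give a controlled isometry $P\cong\Hyp(F)\oplus F^\perp/F$.

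The nonzero eigenvalues of $\Phi$ have modulus at least $\|\Phi'\|^{-1}$. So $Jb\mapsto|\Phi|^{1/2}b$ is approximable, with approximable inverse, and identifies $P$ with the range of $\Phi$. We give $P$ the resulting Euclidean structure, in which the form is represented by an orthogonal involution. The same is true for $\Hyp(Q)$ with the sum of a Euclidean norm on $Q$ and its dual. Euclidean adjoints are denoted by $\dagger$.

\subsection{Data and states}

\begin{definition}
A \emph{datum} consists of a based cochain complex $(S,\delta)$ in degrees $m,\dots,n$, a cochain map $j\colon S\to\Omega$ and a bilinear form $\psi$ on $S^m\times S^{m+1}$, all controlled, such that
\[\int jx\wedge jx=2\psi(x,\delta x)\quad\text{for }x\in S^m.\]
We write $F=S^m$ and $L=S^{>m}$, and $Z$ for the cocycles in $L^{m+1}$.

A \emph{morphism} $S\to S'$ consists of a cochain map $u$, a homotopy $h$ with $j'u=j+dh+h\delta$, and a skew form $\nu$ on $L^{m+1}$, all controlled, such that for $x\in F$ and $z\in Z$
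\begin{equation}\label{eq:morphism}
\psi'(ux,uz)=\psi(x,z)+\int\bigl(jx+\tfrac12h\delta x\bigr)\wedge hz+\int hx\wedge j'uz+\nu(\delta x,z).
\end{equation}
It is \emph{regular} if the three maps
\[u\colon F\to F',\qquad u\colon L^{m+1}\to L'^{m+1},\qquad \delta\colon F'/uF\to L'^{m+1}/uL^{m+1}\]
have controlled left inverses.
\end{definition}

Since $m$ is even, $\int d\alpha\wedge\omega=\int\alpha\wedge d\omega$ for $\alpha\in\Omega^{m-1}$. It follows that for $z=\delta x$ the right side of~\eqref{eq:morphism} equals $\frac12\int j'ux\wedge j'ux$. So we may change $j$ by any homotopy and define the new $\psi$ by~\eqref{eq:morphism}. The same rule shows that morphisms compose. The composite has homotopy $h+h'u$ and skew form
\[\nu(y,z)+\nu'(uy,uz)+\tfrac12\int(hy\wedge h'uz-h'uy\wedge hz).\]
Composites of regular morphisms are regular.

A \emph{triple} of a datum is an element $(\omega,y,\mu)\in\Omega^m\oplus Z\oplus(L^{m+1})^*$ with $d\omega=jy$. It is \emph{null} if $y=0$ and there is $\alpha$ with $\omega=d\alpha$ and $\mu(z)=\int\alpha\wedge jz$ for $z\in Z$. Let $P$ be the space of triples modulo null triples, with the form
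\[\langle(\omega,y,\mu),(\omega',y',\mu')\rangle=\int\omega\wedge\omega'-\mu(y')-\mu'(y).\]
The triples $(0,0,\mu)$ are called \emph{meridians}. The map
\[e\colon F\to P,\qquad e(x)=(jx,\delta x,\psi(x,\cdot))\]
has isotropic image.

Call a datum \emph{normal} if $jF\subset wC^m$ and $L=C^{>m}\oplus G$, where $j=w$ on $C^{>m}$, the space $G$ lies in degree $m+1$, and $\delta$ and $j$ vanish on $G$. In this case $\Cone(j|_L)$, which is $\Omega^k\oplus L^{k+1}$ in degree $k$, is equivalent to a complex in degrees $\le m$.

\begin{lemma}\label{lem:P}
For a normal datum, $P$ is a rational quadratic space. It is generated by the triples $(w\zeta,\delta\zeta,0)$, $(0,y,0)$ and $(0,0,\mu)$, where $\zeta,y,\mu$ run through the bases of $C^m$, $G$ and $(L^{m+1})^*$. Every triple is the sum of a combination of generators and a null triple, in a controlled way. The form $\alpha$ of a null triple can be chosen to depend on the triple in a controlled way.
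\end{lemma}

\begin{proof}
The decomposition of a triple exists because $\Cone(w)$ has a controlled contraction. The Gram matrix is the sum of a hyperbolic form on $G\oplus G^*$ and a matrix $\Phi$ on $C^m\oplus(C^{m+1})^*$. Up to signs, $\Phi$ is a differential of the cone of the duality map of $C$. This cone has a controlled rational contraction, which provides $\Phi'$. It also writes each element of $\ker\Phi$ as a null triple with $\alpha\in wC^{m-1}$.
\end{proof}

\begin{definition}
A \emph{state} for a metric $g$ is a triangulation of $N$ with a rational normal datum such that $e$ has a controlled rational left inverse. We then regard $F$ as an isotropic summand of $P$ and put $V=F^\perp/F$.
\end{definition}

\begin{lemma}\label{lem:normalize}
Every rational datum has a rational regular morphism to a state of bounded complexity, which is the identity on $F$.
\end{lemma}

\begin{proof}
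Put $G'=L^{m+1}\oplus F^*$. Let $uy=(Ijy,y,0)$ on $L^{m+1}$ and $u=Ij$ in higher degrees. On $F'=F$ put $\delta'=u\delta$ and $j'=wIj$. Choose a rational homotopy $h$ from $j$ to $wIj$. Define $\psi'(x,(\zeta,y,\phi))$ as $\phi(x)$ plus the right side of~\eqref{eq:morphism} with $z=y$ and $\nu=0$. The term $\phi(x)$ gives a left inverse of $e'$.
\end{proof}

Given a morphism, we say that a triple $(\omega+hy,uy,\mu')$ \emph{continues} the triple $(\omega,y,\mu)$. We always understand that $\mu'$ is bounded in terms of the vectors from which it is constructed.

\begin{lemma}\label{lem:regular}
Let $S\to S'$ be a regular morphism of states. There are a controlled isometric embedding $\iota\colon P\to P'$, which sends each triple to a continuation of it, and a summand $Q=Q_0\oplus Q_1$ of $P'$, represented by meridians in a controlled way, such that
\[P'=\iota(P)\oplus\Hyp(Q),\quad \iota|_F=u,\quad F'=\iota(F)\oplus Q_1^*,\quad V'=\iota(V)\oplus\Hyp(Q_0).\]
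If the morphism is rational, so is this decomposition.
\end{lemma}

\begin{proof}
Call $(\omega,y,\mu)$ and $(\omega+hy,uy,\mu')$ \emph{related} if
\[\mu'(uz)=\mu(z)+\int\bigl(\omega+\tfrac12hy\bigr)\wedge hz+\nu(y,z)\quad\text{for }z\in Z.\]
Passing to related triples preserves the form. The left inverse of $u$ provides a related triple for every triple of $S$, in a controlled way. By~\eqref{eq:morphism}, $e(x)$ is related to the difference of $e'(ux)$ and a null triple with $\alpha=hx$.

Both $\Cone(j|_L)$ and $\Cone(j'|_{L'})$ are split exact in degrees $m+1$ and $m+2$. Hence $\Cone(u|_L)$ is split exact in degree $m+2$. As $u$ is split injective on $L^{m+1}$, the cohomology of this cone in degree $m+1$,
\[K=\{(y',y_2)\in L'^{m+1}\oplus L^{m+2}\mid\delta y'=uy_2,\ \delta y_2=0\}\big/\{(uy,\delta y)\},\]
is a summand of a based space. Define $\kappa\colon P'\to K$ by $\kappa(\omega',y',\mu')=[(y',0)]$.

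This map has a controlled right inverse. Indeed, for $(y',y_2)$ as above we have $d(j'y'-hy_2)=jy_2$. Split exactness in degree $m+1$ gives $\omega$ and $y$ with $\delta y=y_2$ and $j'y'-hy_2=jy+d\omega$. Then $(\omega-hy,y'-uy,0)$ is a triple with the required image.

So $Q=\kappa^*(K^*)$ is a summand consisting of meridians, and $Q^\perp=\ker\kappa$. The triples in $\ker\kappa$ are exactly those related to a triple of $S$. Therefore the relation induces a controlled isometry $P\cong Q^\perp/Q$, which takes $x\in F$ to $ux$.

Write $F'=uF\oplus F_1$. By regularity, $\kappa$ maps $F_1$ isomorphically onto a summand of $K$. Let $K_0$ be a complement, and let $Q=Q_1\oplus Q_0$ be the dual decomposition. Lift $K_0$ to $P'$. Since $F$ is a summand of $P$, we can correct the lift by vectors of $Q^\perp$ to make it perpendicular to $uF$. Next we correct it by vectors of $Q_1$ to make it perpendicular to $F_1$, and by vectors of $Q_0$ to make it isotropic. Together with $F_1$ it spans an isotropic copy of $Q^*$. Let $\iota(P)=(Q\oplus Q^*)^\perp$.
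\end{proof}

\begin{remark}\label{rem:regular}
The proof does not need $S$ to be normal. It uses only that $P$ is a quadratic space generated by a controlled family of triples, that $F$ is a summand of $P$, and that $\Cone(j|_L)$ is split exact in degrees $m+1$ and $m+2$.
\end{remark}

\section{Three operations on states}\label{sec:operations}

In each of the following operations, the essential point is that the complexity of the result is independent of some of the input.

\subsection{Making room}

\begin{lemma}\label{lem:room}
For every bound $a$ there is a bound $a'$ with the following property. Let $S$ be a state for $g$ and $X\subset N$ a graph, both of complexity $\le a$, and let $\Gamma$ be the $1$-skeleton of the triangulation. For every $\ell$ there are a metric $g'\ge g/a'$ equal to $g$ near $X$, a state $S'$ for $g'$ of complexity $\le a'$, and a rational regular morphism $S\to S'$ which is the identity on $F$, such that:
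\begin{itemize}
\item[i)] $d_{g'}\le a'(d_g+1)$ on a set containing $X$ and the basis of $S$;
\item[ii)] the product graph $\Gamma\times\{0,\dots,\ell\}^2$ has an $a'$-Lipschitz map to $(N,g')$ with at most $a'$ vertices per unit ball, and $\Gamma\times\{(0,0)\}$ is mapped into the set in~i), close to $\Gamma$;
\item[iii)] $\|u\|\le a'$, and the decomposition of Lemma~\ref{lem:regular} has complexity $\le a'$ for $g'$.
\end{itemize}
The complexity of the pair $(g,g')$ is bounded in terms of $a$ and $\ell$.
\end{lemma}

\begin{proof}
Push $\Gamma$ off $X$. Take a triangulated regular neighbourhood $A_0$ of it which misses $X$, and a smooth one $A\subset\operatorname{int}A_0$. Move the basis of $S$ slightly so that it avoids $A_0$. The complex $\Omega(A_0)$ is equivalent to one in degrees $0$ and $1$. So a rational homotopy makes $w$ vanish over $A_0$ in degrees $\ge m$. After the corresponding change of $j$, both $j$ and the generators of $P$ vanish over $A_0$.

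Make $g$ a product on a collar of $\partial A$ in $A$, and stretch this collar to length $\ell$. Call the result $g'$. Triangulate with bounded complexity, keeping a subdivision of the old triangulation outside $A_0$. Our datum is still rational of bounded complexity, and we apply Lemma~\ref{lem:normalize} to it.

To get~iii) from Remark~\ref{rem:regular}, we need split exactness of $\Cone(j|_L)$ for $g'$, uniformly in $\ell$. Let $\Omega_0$ be the complex of forms vanishing on $A$, and consider
\[0\to\Omega_0\to\Omega\to\Omega(A)\to0.\]
For $g$ the last term is equivalent to a complex in degrees $0,1$. So the cone of $L\to\Omega_0$ is split exact in degrees $m+1$ and $m+2$. This cone is unaffected by the stretching. The manifold $\partial A$ has a handle decomposition of bounded complexity with indices $0,1,n-2,n-1$. So for $g'$ the complex $\Omega(A)$ is equivalent, uniformly in $\ell$, to one with no terms in degrees $3,\dots,n-3$. The required split exactness follows.

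The stretched collar contains $\Gamma\times\{0,\dots,\ell\}$. Repeating the construction with this graph in place of $\Gamma$ gives~ii).
\end{proof}

\begin{lemma}\label{lem:routing}
In the situation of Lemma~\ref{lem:room}, let $M\colon B_1\to B_2$ be a rational map of based spaces, of complexity $\le b$ for $g$. Suppose that a set of basis vectors of complexity $\le a$ is marked. Then there are a based space $T$ and a factorization
\[M=M_2M_0^{-1}M_1,\qquad M_0\colon T\to T,\]
such that $M_0^{-1}$ has complexity bounded in terms of $a$ and $b$. For some $\ell$ depending only on $a$ and $b$, the unmarked basis vectors can be placed so that $B_1,B_2,T$ and $M_0,M_1,M_2$ have complexity for $g'$ bounded in terms of $a$ alone.
\end{lemma}

\begin{proof}
Each coordinate of $Mx$ is computed from nearby coordinates of $x$ by boundedly many operations of copying, adding, changing sign and dividing by an integer. Introduce one unknown and one equation for each operation. A division by $k$ is expressed by $k$ unknowns which are required to be equal and to add up to the given value, the sum being formed one term at a time. We get a system $M_0\tau=M_1x$ with $Mx=M_2\tau$. Its coefficients are $0,\pm1$, with an absolutely bounded number of nonzero ones in each row and column. It is uniquely solvable for every right hand side, by a local formula.

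Regard the unknowns, the equations and the basis vectors of $B_1,B_2$ as nodes, and the nonzero coefficients as wires. Assign to each node a nearby vertex of $\Gamma$ and to each wire a short path in $\Gamma$. Number the unmarked nodes and the wires by $1,\dots,\ell$, so that objects using a common vertex have different numbers. Marked nodes get the number $0$. Place the node with vertex $v$ and number $i$ at $(v,i,i)$. Lay the wire with number $k$ along
\[(v,i,i)\to(v,i,k)\to(v,k,k)\to(v',k,k)\to(v',i',k)\to(v',i',i').\]
The number of wires through any vertex is bounded in terms of $a$. Finally, cut each wire into unit steps by further copying equations.
\end{proof}

If $B_2=B_1^*$, we treat a basis vector and its dual as one node.

\subsection{Walls}
Let $S$ be a state, and identify $V$ with a complement of $F$ in $F^\perp$. A \emph{wall} consists of a based space $B$ and rational controlled maps $J\colon B\to V$ and $\beta\colon B\to B^*$ such that $\beta$ is invertible and $\beta+\beta^*=J^*J$.

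A wall defines a new state. We add $B^*$ to $G$, so that $P$ becomes $P\oplus\Hyp(B)$. We add $B$ to $F$ and put
\[e(b)=(Jb;\beta b,b)\in P\oplus B^*\oplus B.\]
These vectors are isotropic and perpendicular to $F$, and the last coordinate splits them off. The inclusion of the old state is a morphism with $h=0$. It need not be regular. The map $v\mapsto(v;J^*v,0)$ is an isometry from $V$ to the new space $V$, surjective for reasons of dimension. We use it to identify the two spaces.

Let $v\in V$ and $b=(\beta^*)^{-1}J^*v$. Then $(v;0,b)$ continues $v$ and is perpendicular to the new $F$. Subtracting $e(b)$ shows that its class is
\begin{equation}\label{eq:wall}
\widetilde\Theta v=v-J(\beta^*)^{-1}J^*v.
\end{equation}
We call $\widetilde\Theta$ the \emph{isometry of the wall}.

\begin{proposition}\label{prop:wall}
Let $S$ and $X$ be as in Lemma~\ref{lem:room}. Let $\Theta$ be a product of three exponentials of approximable skew operators on $V$, and let $\eta>0$. Then for some $\ell$ there is a wall for $S'$ with isometry $\widetilde\Theta\oplus1$ on $V'=V\oplus\Hyp(Q_0)$, where $\|\widetilde\Theta-\Theta\|\le\eta$. The complexity of the resulting state is bounded in terms of $a$ alone. The numbers $\ell$ and $\|\beta^{-1}\|$ are bounded in terms of $a$, $\eta$ and the approximability bounds.
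\end{proposition}

\begin{proof}
Write $\Theta=\Theta_{2k}\cdots\Theta_1$ with approximable isometries $\Theta_i$ close to $-1$. Then $\Theta_i=1-(\frac12-\alpha_i)^{-1}$ for small approximable skew operators $\alpha_i$. Replace the $\alpha_i$ by close skew approximations which are rational and controlled, and let $\widetilde\Theta$ be the new product.

Let $J\colon V^{2k}\to V$ be the sum. Let $\beta$ be the upper triangular matrix with diagonal entries $\frac12+\alpha_i$ and with identities above the diagonal. Then $\beta+\beta^*=J^*J$, and solving $\beta^*b=J^*v$ row by row shows that~\eqref{eq:wall} gives $\widetilde\Theta$.

To obtain a based space, let $J_0\colon B_0=V\oplus\ker J_0\to V$ be the generators and put $B=B_0^{2k}$. On $(\ker J_0)^{2k}$ let $J=0$, and let $\beta$ be the invertible skew form which pairs the summands two by two through the Euclidean inner product. After the substitution $b_1\mapsto b_1-b_2-\dots-b_{2k}$ we have
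\[J=(J_0,0,\dots,0),\qquad\beta=\tfrac12J^*J+M-M^*\]
for a rational controlled $M$.

Apply Lemma~\ref{lem:routing} to $M$, marking the first copy of $B_0$. Enlarge $B$ by $T\oplus T^*$, extend $J$ by zero, and replace $M$ by the bilinear form
\[\bigl((b,\tau,\rho),(b',\tau',\rho')\bigr)\mapsto(M_2\tau)(b')+\rho'(M_1b-M_0\tau).\]
The block of the new $\beta$ on $T\oplus T^*$ is invertible, and its Schur complement is the old $\beta$. So the new $\beta$ is invertible and~\eqref{eq:wall} is unchanged. Now $B$, $J$ and $\beta$ have complexity for $g'$ bounded in terms of $a$.
\end{proof}

\subsection{Contracting a state}

\begin{proposition}\label{prop:contract}
For every integer $q$ there is a bound $a_0$ with the following property. Let a bound $a$ and numbers $\eps,R>0$ be given, and let $\lambda$ be sufficiently large in terms of them. Let $S$ be a state for $g$ and $X\subset N$ a graph with edges of length $\le\lambda$, both of complexity $\le a$. Let $\pi\colon X^+\to X$ be a morphism of graphs such that the fibres of $\pi$ and the valences of $X^+$ are at most $q$. Then there are a metric $g^+$, a state $S^+$ for $g^+$ and an embedding $X^+\subset N$ such that:
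\begin{itemize}
\item[i)] For $g^+$, the complexity of $S^+$ and $X^+$ is $\le a_0$, and the edges of $X^+$ have length $\le\lambda$.
\item[ii)] There is a regular morphism $S\to S^+$ with $\|u\|\le\eps$. Its control and the complexity of the pair $(g,g^+)$ are bounded in terms of $a,\eps,R,\lambda$.
\item[iii)] The embedding of $X^+$ is $\eps$-close to $\pi$ for $g$. Every $g^+$-ball of radius $R$ either has $g$-diameter $\le\eps$, or lies in a solid cylinder around a segment of an edge of $X^+$. This cylinder meets $X^+$ only in the segment and lies within $g$-distance $\eps$ of it.
\end{itemize}
\end{proposition}

\begin{proof}
A bound is called \emph{absolute} if it depends only on $q$.

\vspace{2mm}
{\it Step 1: A thin support.} Identify $C^{n-k}$ with the cellular $k$-chains of the dual cell decomposition. Form a complex $\Sigma$ from the dual $(m-1)$-skeleton by attaching an $(m-1)$-sphere at a nearby vertex for each basis vector of $G$, and an $m$-cell for each basis vector $x$ of $F$. Here we first multiply $x$ by a common denominator. The attaching map is the sum, along short paths, of the attaching maps of the dual cells occurring in $w^{-1}jx$ and of the spheres occurring in $\delta x$. Then $S$ is the cellular chain complex of $\Sigma$, and $w^{-1}j$ is induced by a map $\Sigma\to N$ which collapses the spheres.

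Put this map in general position. It is then an embedding up to isolated double points. Embed $X^+$ within $\eps$ of $\pi$ and away from the image of $\Sigma$. Let $A^-\subset\operatorname{int}A$ be triangulated regular neighbourhoods of this image which miss $X^+$. By duality, after a rational homotopy $j$ has support in $A^-$. Moreover the map
\[\mathcal D\colon\Omega^*(A)\to(S^{n-*})^*,\qquad\alpha\mapsto\int\alpha\wedge j(\cdot)\]
corresponds to the pull-back of cochains from the image of $\Sigma$ to $\Sigma$. So its cone is equivalent to a complex in degrees $\le1$.

\vspace{2mm}
{\it Step 2: A null-homotopy.} The only nonzero component of $\mathcal Dj$ is the form $\int jx\wedge jx'=\psi(x,\delta x')+\psi(x',\delta x)$. Thus $\psi$ and its transpose form a null-homotopy of $\mathcal Dj$. Since $S$ lies in degrees $\ge m$, this null-homotopy lifts through $\mathcal D$. We obtain a rational controlled $\sigma\colon S\to\Omega^{*-1}(A)$ with
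\[j=d\sigma+\sigma\delta\quad\text{on }A,\]
such that $\mathcal D\sigma$ differs from the given null-homotopy by $dk-k\delta$, where $k$ has degree $-2$. For $x\in F$ and $z\in Z$ this says
\[\int\sigma x\wedge jz=\psi(x,z)-k(\delta x,z),\qquad\int\sigma z\wedge jx=\psi(x,z)+k(z,\delta x).\]
Hence there is a controlled skew form $\nu$ with
\begin{equation}\label{eq:sigma}
\tfrac12\int(\sigma x\wedge jz+jx\wedge\sigma z)=\psi(x,z)+\nu(\delta x,z).
\end{equation}
Choose a smooth collared hypersurface $Y\subset\operatorname{int}A\setminus A^-$ separating $A^-$ from $\partial A$.

\vspace{2mm}
{\it Step 3: The metric.} Fix $q$ directions in $\bbR^n$. We may choose the embedding of $X^+$ and a metric $g^\flat$ so that $g^\flat$ is a product on the collar of $Y$ and is flat near $X^+$, with straight edges which leave the vertices in the fixed directions. All bounds so far, including those for the pair $(g,g^\flat)$, are independent of $\lambda$.

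Multiply lengths by $\lambda^{2/3}$. For large $\lambda$, the curvature and injectivity radius of $N$ and $Y$ now have absolute bounds. We mollify outside the flat region, keeping the product structure. The flat region has radius of order $\lambda^{2/3}$, and the edges have length $O(\lambda^{5/3})$.

Next we shorten the edges. Let $s$ be arc length on an edge and $x\in\bbR^{n-1}$ the normal coordinate. Choose a function $\rho(s)\ge1$ with $\rho^{(i)}=O(\rho^{1-i})$ which equals $1$ up to a large absolute distance from the ends, and is comparable to the distance from the ends elsewhere. Let $\vartheta$ be a cutoff function equal to $1$ near $0$ and to $0$ on $[1,\infty)$. Replace $ds^2+dx^2$ by
\[f^2ds^2+dx^2,\qquad f=\rho^{-\vartheta(|x|\rho^{-1/3})/2}.\]
The change takes place in disjoint tubes of radius $O(\lambda^{5/9})$, which lie in the flat region. All iterated derivatives of $\log f$ along the orthonormal frame $f^{-1}\partial_s,\partial_x$ are absolutely bounded. So the new metric and the graph $X^+$ have absolute complexity. The edges now have length $O(\lambda^{5/6})$, which is at most $\lambda$.

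This metric has the property of balls stated in~iii), for any radius fixed before $\lambda$. To see this, take $\rho_0$ large compared with that radius. If a ball misses the parts of the tubes where $\rho>\rho_0$, its $g$-diameter is $O(\rho_0^{1/2}\lambda^{-2/3})$. Otherwise it stays within bounded distance of one tube and over the region $\rho>\rho_0/2$, because leaving that region costs a length of order $\rho_0^{1/2}$. It then lies in a cylinder of $g$-radius $O(\lambda^{-1/9})$. The remaining steps decrease distances at most by an absolute factor and do not change the metric near $X^+$. So~iii) will hold.

\vspace{2mm}
{\it Step 4: Spreading over a collar.} Triangulate $Y$ with absolute complexity. Outside $A^-$ we have $d\sigma=-\sigma\delta$. By simplicial approximation, $\sigma$ is homotopic on the collar to the pull-back of $w\bar\sigma$, for a rational map $\bar\sigma\colon S\to C^{*-1}(Y)$ with $\delta\bar\sigma=-\bar\sigma\delta$. Changing $\sigma$ near the collar by this homotopy, we may assume that the two are equal. This does not affect~\eqref{eq:sigma}.

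Stretch a unit piece of the collar to $Y\times[0,D]$, where the integer $D$ will be chosen last. Triangulate $N$ with absolute complexity, using a product triangulation on this piece. Let $\chi_i$ be the function on $N$ which falls linearly from $1$ to $0$ across $Y\times[i-1,i]$, equals $1$ on the side of $A^-$, and equals $0$ on the other side. Put $\chi=D^{-1}\sum\chi_i$ and $h=-\chi\sigma$. Then
\[j+dh+h\delta=-d\chi\wedge\sigma.\]
For $x\in F$ and $z\in Z$ the two integrals in~\eqref{eq:morphism} are
\begin{align*}
\int\bigl(jx+\tfrac12h\delta x\bigr)\wedge hz&=-\int jx\wedge\sigma z+\tfrac12\int\chi^2\,\sigma\delta x\wedge\sigma z,\\
\int\chi\,\sigma x\wedge d\chi\wedge\sigma z&=\tfrac12\int\chi^2\,(d\sigma x\wedge\sigma z-\sigma x\wedge jz).
\end{align*}
Their sum is $-\frac12\int(jx\wedge\sigma z+\sigma x\wedge jz)$. By~\eqref{eq:sigma}, the right side of~\eqref{eq:morphism} is zero.

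Let $S_Y$ be the sum of $D$ copies of $C^{\ge m-1}(Y)$, shifted up by one degree, with differential $-\delta$. Put $j(\zeta)=-\sum d\chi_i\wedge w\zeta_i$ and $\psi=0$. All wedge products of these forms vanish, so $S_Y$ is a rational datum of absolute complexity.

Enlarge $S_Y$ to a datum $S^\sharp$ by adding $F^D$ in degree $m$ and $(L^{m+1}\oplus C^{m-1}(Y)\oplus F)^D$ in degree $m+1$. The $i$-th copies are placed on $Y\times\{i\}$, and $j$ and $\psi$ vanish on them. The only new component of the differential is
\[M(\zeta,x)=(\delta x_i,\ \zeta_i-\bar\sigma x_i,\ x_i-x_{i+1})_i,\qquad x_{D+1}:=x_D.\]
Define $u\colon S\to S^\sharp$ by
\[ux=D^{-1}(\bar\sigma x;x)_i\quad\text{on }F,\qquad uy=D^{-1}(\bar\sigma y;y,0,0)_i\quad\text{on }L^{m+1},\]
and by $D^{-1}(\bar\sigma y)_i$ in higher degrees. By the computation above, $(u,h,\nu)$ is a morphism. It is regular, since the last two components of $M$ vanish on $uF$ and determine $(\zeta,x)$ modulo $uF$. The complexity of $M$ is independent of $D$, and $\|u\|=O(D^{-1/2})$.

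\vspace{2mm}
{\it Step 5: Restoring the complexity.} Apply Lemmas~\ref{lem:normalize} and~\ref{lem:room} to $S_Y$ and $X^+$. These morphisms are the identity in degree $m$, so they extend by the identity to the added summands of $S^\sharp$. Apply Lemma~\ref{lem:routing} to $M$, marking the coordinates of $\zeta$. Add $T$ in degrees $m$ and $m+1$, and replace $M$ by
\[(\zeta,x,\tau)\mapsto\bigl(M_2\tau,\ M_1(\zeta,x)-M_0\tau\bigr).\]
Putting $\tau=M_0^{-1}M_1(\zeta,x)$ defines a regular morphism to this datum, with norm independent of $D$. The new datum has absolute complexity, and Lemma~\ref{lem:normalize} turns it into a state $S^+$ of absolute complexity. The composite morphism $S\to S^+$ has norm $O(D^{-1/2})$, which is at most $\eps$ for large $D$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{A tower of graphs}\label{ss:tower}
Let $s_1,\dots,s_{11}$ be a basis of a free subgroup of $\mathrm{SL}_2(\bbZ)$. The subgroup $\langle s_1,s_2\rangle$ is Zariski dense. By strong approximation and a theorem of Bourgain and Gamburd~\cite{bg}, there is a prime $p$ such that $s_1,s_2$ generate every $\mathrm{SL}_2(\bbZ/p^k)$ and the Cayley graphs form a family of expanders. Put $\Lambda_0=\Lambda_1=1$ and $\Lambda_k=\mathrm{SL}_2(\bbZ/p^{k-1})$ for $k\ge2$.

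We will construct finite connected simple graphs $\Gamma_0,\Gamma_1,\dots$ of valence at most $3$, with injections from the vertices of $\Gamma_{t-1}$ to those of $\Gamma_t$. The \emph{base graph} is their disjoint union, with an edge from each vertex to its image and two loops at each vertex. Label the two loops by $s_1,s_2$. Orient the other edges and label them greedily by $s_3,\dots,s_{11}$, so that adjacent edges have different labels. Then a path without backtracking reads a reduced word.

Let $X_t$ be the graph with vertices $(v,\gamma)$, where $v\in\Gamma_s$, $s\le t$ and $\gamma\in\Lambda_{t-s}$. We call $t-s$ the \emph{age} of the vertex. For each base edge from $v$ to $v'$ with label $s_i$, and each $\gamma$ in the larger of the two groups over $v$ and $v'$, there is an edge from $(v,\gamma)$ to $(v',\gamma s_i)$. Here each coordinate is reduced to the appropriate group.

Let $X_t^+\subset X_{t+1}$ be the subgraph spanned by the vertices of positive age. It does not depend on $\Gamma_{t+1}$. Reduction defines a morphism $\pi\colon X_t^+\to X_t$. Its fibres and all valences are at most $q=p^3+8$. From now on we call a bound \emph{absolute} if it depends only on this $q$.

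\subsection{The sequence of metrics}\label{ss:sequence}
Let $a_0$ be as in Proposition~\ref{prop:contract}. Suppose that we have a metric $g_t$, a state $S_t^0$ and an embedding of $X_{t-1}^+$, of complexity $\le a_0$. Let $B_t$ be the generators of the space $V_t^0$ of this state. For $t=0$ we take the round metric, $F=G=0$ and the empty graph, enlarging $a_0$ if necessary. We perform three steps.

\vspace{2mm}
{\it Step 1.} Choose $\Gamma_t$ and extend the embedding to $X_t$, so that $\Gamma_t\to(N,g_t)$ is a quasi-isometry. We can do this with absolute bounds for the complexity, the quasi-isometry constants and the lengths of the new edges. Move the basis of $B_t$ to nearby vertices of $\Gamma_t$. The based space
\[E_t=\bigoplus_{s<t}B_s\otimes\ell^2(\Lambda_{t-s})\]
is placed on the vertices of $X_t$ and has absolute complexity. Add $E_t^*$ to $G$. We get a state $S_t$ with $V_t=V_t^0\oplus\Hyp(E_t)$, where $E_t$ consists of meridians.

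\vspace{2mm}
{\it Step 2.} Apply Proposition~\ref{prop:wall} to $S_t$ and $X_t$, with an isometry $\Theta_t$ of $V_t$ and a number $\eta$ to be specified below. Let $\widetilde\Theta_t$ be the resulting approximation. There is an absolute bound $a_1$ for the complexity of the new state and of $X_t$, for the norm of the morphism, and for the factor by which distances decrease.

\vspace{2mm}
{\it Step 3.} Apply Proposition~\ref{prop:contract} with $a=a_1$. This gives $g_{t+1}$, $S_{t+1}^0$ and the embedding of $X_t^+$.

\vspace{2mm}
The parameters in Step~3 are chosen as follows. Let $a_2$ be an absolute bound for the $g_t$-diameter of the closed star of a vertex of age $0$, and put $R=2a_2+4$. Let $\eps_0<1/6$ be an absolute number below the convexity radius of $g_t$, such that the $3\eps_0$-neighbourhood of any subgraph of $X_t$ deforms into that subgraph along tracks of bounded length. Put $\eps=\eps_0/a_1$, and fix $\lambda$ large enough for Proposition~\ref{prop:contract} and larger than the lengths of the new edges. None of these choices depends on the walls. We record three consequences.
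\begin{itemize}
\item[(A)] The composite morphism $S_t\to S_{t+1}$ has $\|u\|\le\frac12$.
\item[(B)] We have $V_{t+1}^0=\iota(V_t)\oplus\Hyp(Q_t)$, where $Q_t$ consists of meridians. This decomposition is controlled for $g_{t+1}$, independently of $t$ and of the walls. A vector $v\in V_t$ is continued by $\iota\widetilde\Theta_tv$.
\item[(C)] Proposition~\ref{prop:contract}~iii) holds for the metrics $g_t$ and $g_{t+1}$, with $\eps_0$ in place of $\eps$.
\end{itemize}
For~(B) we combine Lemma~\ref{lem:room}~iii), the identification of the spaces $V$ across the wall, and Lemma~\ref{lem:regular} for Step~3.

\subsection{Approximable Lagrangians}\label{ss:lagrangians}
For a Lagrangian $U$ let $U^\circ$ be its Euclidean orthogonal complement, which is again a Lagrangian.

\begin{lemma}\label{lem:lagrangian}
There are Lagrangians $U_t\subset V_t$, and the $\Theta_t$ can be chosen as in Proposition~\ref{prop:wall} with approximability bounds independent of $t$ and $\eta$, such that for $t\ge1$ the map
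\[V_{t-1}\oplus(Q_{t-1}\oplus E_t)\to V_t,\qquad(v,y)\mapsto\Theta_t(\iota v+y)\]
has the following properties. It maps $U_{t-1}\oplus Q_{t-1}\oplus E_t$ onto $U_t$, multiplying Euclidean norms by $2$. It maps $U_{t-1}^\circ$ into $U_t^\circ$, multiplying them by $\frac12$.
\end{lemma}

\begin{proof}
Since $H^m(N)=0$, the meridians form a Lagrangian $U_0$ in $V_0$. Put $\Theta_0=1$.

Let $t\ge1$. The isometry $V_{t-1}\oplus\Hyp(Q_{t-1})\to V_t^0$ from~(B) has a polar decomposition $e^{\xi}O$. Here $\xi$ is skew and approximable, and $O$ preserves both the form and the Euclidean norm. Let $O_1$ be the restriction of $O$ to $V_{t-1}$, and extend $\xi$ by zero to $V_t$.

There is a second approximable embedding $\varphi\colon V_{t-1}\to\Hyp(E_t)$ which preserves both structures. On $\Hyp(E_{t-1})$ it is the normalized pull-back along $\Lambda_{k+1}\to\Lambda_k$. It maps $V_{t-1}^0$, identified with the range of its Gram matrix $\Phi$, to the summand $\Hyp(B_{t-1})$ by
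\[v\mapsto2^{-1/2}\bigl(v,-\operatorname{sign}(\Phi)v\bigr).\]
The images of $O_1$ and $\varphi$ are orthogonal. So the rotation
\[\varrho=\exp\bigl(\tfrac\pi2(\varphi O_1^\dagger-O_1\varphi^\dagger)\bigr)\]
is an isometry with $\varrho O_1=\varphi$ and $\varrho\varphi=-O_1$. Put
\[U_t=\varrho\,(OU_{t-1}\oplus OQ_{t-1}\oplus E_t),\qquad\Theta_t=2^{\,2p_t-1}\varrho\,e^{-\xi},\]
where $p_t$ is the Euclidean projection onto $U_t$. The operator $2p_t-1$ is skew, and the two mapping properties are clear. The bounds for $\xi$, $O$ and $\varphi$ do not depend on $t$ or on the walls, by~(B) and Lemma~\ref{lem:room}~i). It remains to show that the $p_t$ are uniformly approximable.

Let $\Pi_t$ be the Euclidean projection of $V_t$ onto $E_t$. It preserves $\Hyp(B_{t-1})$, the space $\varphi\Hyp(E_{t-1})$, and their orthogonal complement in $\Hyp(E_t)$. Let $\Pi'$ be its part on the first space. On the second it equals $\varphi\Pi_{t-1}\varphi^\dagger$, and the third is fixed by $\varrho$. Let $\Pi''$ be the projection onto $OQ_{t-1}$. Then
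\[p_t-\Pi_t=\varphi(p_{t-1}-\Pi_{t-1})\varphi^\dagger+r_t,\qquad r_t=\Pi''+O_1\Pi_{t-1}O_1^\dagger+\varrho\Pi'\varrho^\dagger-\Pi'.\]
The operators $r_t$ are uniformly approximable, and $r_t$ is supported on $V_t^0\oplus\Hyp(B_{t-1})$. With $r_0=p_0$ we get
\[p_t=\Pi_t+r_t+\sum_{s<t}\varphi^{t-s}r_s(\varphi^\dagger)^{t-s}.\]
The term with index $s$ is supported over $\Gamma_{s-1}\cup\Gamma_s$. Terms whose indices have the same parity thus have disjoint supports, and it suffices to approximate each term uniformly.

Such a term arises from an approximable matrix on $\Hyp(B_{s-1})\oplus\Hyp(B_s)$ by tensoring each entry with the rank one operator between the constant unit vectors of two fibres. Approximate this matrix by one which is controlled for $g_s$. For each nonzero entry choose a path of bounded length in the base graph between the two vertices involved. A base edge defines an operator of norm one between its two fibres, namely a translation combined, if the ages differ, with a normalized pull-back or its adjoint. This operator preserves the constant unit vectors and moves supports by at most $\lambda$ for $g_t$. Composing along the paths, we lift the matrix to an operator that is controlled for $g_t$.

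The term in question is close to this lift times the projection onto fibrewise constant vectors. By expansion, that projection is uniformly approximated by powers of the lazy random walk along the edges labelled $s_1,s_2$. These powers are controlled.
\end{proof}

We use these $\Theta_t$ in Step~2. Consider the following operator between Hilbert sums:
\begin{equation}\label{eq:transfer}
\begin{gathered}
\bigoplus_{t\ge0}V_t\oplus\bigoplus_{t\ge1}(Q_{t-1}\oplus E_t)\to\bigoplus_{t\ge1}V_t,\\
(v,y)\mapsto\bigl(v_t-\widetilde\Theta_t(\iota v_{t-1}+y_t)\bigr)_t.
\end{gathered}
\end{equation}
With $\Theta_t$ in place of $\widetilde\Theta_t$ it is a direct sum of two operators. The one with target $\bigoplus U_t$ is the difference of an operator of norm $\le1$ and twice a Euclidean isomorphism. The one with target $\bigoplus U_t^\circ$, restricted to $v_0=0$, is the identity minus an operator of norm $\frac12$. So there is a right inverse of norm $\le2$. Since $\|\iota\|$ is bounded independently of the walls, we can fix $\eta$ so small that~\eqref{eq:transfer} itself is surjective.

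This completes the construction. The numbers $\ell$ and $\|\beta^{-1}\|$ in Step~2 are bounded independently of $t$, and hence so is the complexity of the pairs $(g_t,g_{t+1})$. Interpolating with a fixed cutoff function defines $g_t$ for all real $t\ge0$, and
\[W=\bigl(N\times[0,\infty),\ dt^2+g_t\bigr)\]
has bounded geometry.

\subsection{The $L^2$-cohomology of $W$}

\begin{proposition}\label{prop:vanishing}
The unreduced $L^2$-cohomology of $W$ is finite-dimensional in all degrees $\ge m+1$.
\end{proposition}

\begin{proof}
All sums below are Hilbert sums over $t\ge0$. Cover $W$ by the slabs $N\times(t-\frac23,t+\frac23)$. By the Mayer--Vietoris sequence, up to finite-dimensional spaces the cohomology in question is that of the mapping fibre of $1-\mathrm{sh}$ on $\bigoplus\Omega(N,g_t)$, where $\mathrm{sh}$ is the shift from $t$ to $t+1$.

Let $\mathcal E=\bigoplus\Cone(j_t|_{L_t})$, with differential $(\omega,y)\mapsto(d\omega-jy,-\delta y)$. The shift extends to $\mathcal E$ by $f(\omega,y)=(\omega+hy,uy)$. On the quotient $\bigoplus L_t[1]$, the map $1-u$ is invertible by~(A). So we may use the mapping fibre of $1-f$ on $\mathcal E$ instead. Since $H^k(\mathcal E)=0$ for $k>m$, its cohomology vanishes above degree $m+1$, and in degree $m+1$ it is
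\[\mathcal H=\operatorname{coker}\bigl(1-f\colon H^m(\mathcal E)\to H^m(\mathcal E)\bigr).\]
By Lemma~\ref{lem:P}, forgetting $\mu$ gives a well defined surjection $\theta\colon\bigoplus P_t\to\mathcal H$. It kills square summable sequences of meridians. It takes the same value on a square summable sequence of triples and on a sequence of continuations. We examine $\theta$ on the filtration $F_t\subset F_t^\perp\subset P_t$.

A vector $x\in F_t$ is continued by $ux$. Since $1-u$ is invertible on $\bigoplus F_t$, the map $\theta$ vanishes there.

Hence $\theta$ is defined on $\bigoplus V_t$. By~(B) it kills all sequences
\[\bigl(\widetilde\Theta_t^{-1}v_t-\iota v_{t-1}-y_t\bigr)_t,\qquad y_t\in Q_{t-1}\oplus E_t.\]
As~\eqref{eq:transfer} is surjective, these sequences have finite codimension. So $\mathcal H_0=\theta(\bigoplus F_t^\perp)$ is finite-dimensional.

Finally, $\theta$ induces a surjection $\bigoplus F_t^*\to\mathcal H/\mathcal H_0$, where we identify $P_t/F_t^\perp$ with $F_t^*$. Let $\phi\in F_{t+1}^*$. A triple representing $u^*\phi$ has a bounded continuation representing $\phi$. It suffices to check this for each of the morphisms of which $S_t\to S_{t+1}$ is composed. For a regular morphism, we apply $\iota$ and add a meridian from $Q_1$. For a wall, we add a meridian from $B$, using that $\beta$ has a bounded inverse. Thus the induced map kills $(1-u^*)\bigoplus_{t\ge1}F_t^*$. This subspace has finite codimension, because $1-u^*$ is invertible on $\bigoplus_{t\ge0}F_t^*$.
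\end{proof}

\subsection{Uniform contractibility}

\begin{proposition}\label{prop:contractible}
For every $r$ there are $r'$ and $t_0$ such that, for integers $t\ge t_0$, every $r$-ball in $(N,g_t)$ contracts inside the concentric $r'$-ball.
\end{proposition}

\begin{proof}
Call a subset of $N$ \emph{small at time $s$} if its $g_s$-diameter is at most $a_2+1$. Say that it has \emph{age $k\ge1$ at time $s$} if it lies within $g_s$-distance $3\eps_0$ of the closed star of a vertex of $X_s$ of age $k$. From~(C) we get two rules.
\begin{itemize}
\item[a)] A set of $g_s$-diameter $\le R$ is small or has some age at time $s-1$. It lies in a contractible set of bounded $g_{s-1}$-diameter.
\item[b)] Let a set lie within $g_s$-distance $R/2$ of the star of a vertex $v$ of age $k\ge1$. At time $s-1$ it has age $k-1$ if $k\ge2$, and it is small if $k=1$.
\end{itemize}
For~b), cover the set by $R$-balls centred on the edges of $X_{s-1}^+$ at $v$. Each of them lies within $g_{s-1}$-distance $\eps_0$ of its edge, hence within $2\eps_0$ of the star of $\pi(v)$.

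Write a closed $r$-ball for $g_t$ as a union of at most $k_0=k_0(r)$ closed small pieces, and let time run backwards. Whenever some piece is small and is not the only one, merge it with a piece that it meets. Such a piece exists because the ball is connected. We do this once per time step. By the two rules, every piece is at all times small or has some age.

Let $b$ be a large integer, to be fixed in terms of $r$. There are fewer than $k_0$ mergers. So within $k_0(b+1)$ steps we either reach a single small piece, or we find $b$ consecutive times at which no piece is small. In the first case~a) contracts the ball.

In the second case, let $s$ be the largest of these times. By~b), every piece has age at least $b$ at time $s$. So the ball deforms into a connected subgraph $X'\subset X_s$ with at most $k_1=qk_0$ edges. The ages in $X'$ lie in an interval $[k,k+k_1]$ with $k\ge b-1$. If $b>k_1+1$, then~(C) shows that the inclusion of $X'$ is homotopic to $\pi^{k_1}\colon X'\to X_{s-k_1}$ along short tracks.

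We claim that this map is null-homotopic in its image. The fundamental group of $X'$ is generated by closed paths with at most $2k_1$ edges. The word read along such a path is trivial in $\Lambda_k$. If $b$ is large, it is therefore trivial in the free group, and the image of the path in the base graph cancels by removing backtracks. After applying $\pi^{k_1}$ all ages are at most $k$. The path is then determined by its image in the base graph and by its initial coordinate in $\Lambda_k$. So the backtracks lift, and the claim follows.

All homotopies used have bounded tracks for metrics $g_{s'}$ with $t-s'$ bounded in terms of $r$. These metrics are uniformly bi-Lipschitz to $g_t$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
By Proposition~\ref{prop:vanishing}, in every degree $\ge m+1$ the image of $d$ on $W$ is closed and the space of $L^2$-harmonic forms with absolute boundary conditions is finite-dimensional. A form supported far from $\partial W$ is almost orthogonal to this space. So there are $c>0$ and $t_1$ such that
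\begin{equation}\label{eq:gap}
\|d\omega\|^2+\|d^*\omega\|^2\ge c\,\|\omega\|^2
\end{equation}
for all smooth forms of degree $\ge m+1$ with compact support in $N\times(t_1,\infty)$. As $\dim W=2m+1$, the Hodge star gives~\eqref{eq:gap} in the remaining degrees.

Fix a base point in $N$. For $s$ in a compact interval the pairs $(g_t,g_{t+s})$ have bounded complexity. So along a sequence of integers $t\to\infty$ the pointed families $(N,(g_{t+s})_s)$ converge smoothly to a family of complete metrics $(g^\infty_s)_{s\in\bbR}$ on a manifold $N_\infty$. The manifold
\[M=\bigl(N_\infty\times\bbR,\ ds^2+g^\infty_s\bigr)\]
is a smooth pointed limit of $W$. It is complete and has bounded geometry.

Every compactly supported form on $M$ can be transplanted to $W$ with arbitrarily small distortion, so~\eqref{eq:gap} holds on $M$. Since $M$ is complete, this means $\operatorname{spec}(\Delta_p)\subset[c,\infty)$ for all $p$.

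By Proposition~\ref{prop:contractible}, the metrics $g_s^\infty$ are uniformly contractible with a common function $r\mapsto r'$. An $r$-ball of $M$ at height $s$ lies in the product of $[s-r,s+r]$ and a $g_s^\infty$-ball whose radius is bounded in terms of $r$. So $M$ is uniformly contractible. As the product of a contractible open $12$-manifold and a line, it is diffeomorphic to $\bbR^{13}$ by Stallings' theorem~\cite{stallings}.

For $d>13$ take the Riemannian product $M\times\bbR^{d-13}$. Its Laplacian is the sum of the Laplacians of the factors, and so it is again at least $c$.\qed

\end{document}
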